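# Billiards with two, and with infinitely many, rational caustics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer a question of Genin and Tabachnikov, for both Birkhoff and outer billiards: tables other than ellipses can have rational caustics with different rotation numbers. Any two rotation numbers occur on real-analytic tables arbitrarily close to the circle. This disproves Tabachnikov's conjecture on tables of constant width with a 1/3-caustic. Moreover, real-analytic tables with infinitely many rational caustics are dense.

## 1. Introduction

A *table* is a convex plane domain whose support function $h$ is real-analytic and has $\rho=h+h''>0$. Let $0<p/q<1/2$ be in lowest terms.

- For the inner (Birkhoff) billiard, a *$p/q$-caustic* is a smooth strictly convex caustic whose tangent trajectories all close after $q$ reflections and $p$ turns.
- For the outer billiard, we use the same name for a smooth strictly convex invariant curve consisting of periodic points of rotation number $p/q$.
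- As usual, an inner billiard has a *$1/2$-caustic* if every boundary point lies on a 2-periodic orbit, that is, if the table has constant width.

### The problem

In 2006 Genin and Tabachnikov [GT] asked whether such curves with two different rotation numbers can coexist, for inner or outer billiards, unless the table is an ellipse. In particular, they asked whether the circle is the only table of constant width with a $1/3$-caustic. The first question is Question 4.7 of [BMMT] and is recalled as an old open problem in [BM2]. Tabachnikov conjectured that in a small $C^r$ neighbourhood of the circle ($r=2,\dots,\infty,\omega$) no other table has both constant width and a $1/3$-caustic; see [KK].

### Previous results

Non-elliptic tables with one rational caustic were constructed by Innami [I], by Baryshnikov and Zharnitsky [BZ] and, for outer billiards, in [GT]. Kaloshin and K. Zhang [KZ] proved that inner billiards with one rational caustic are dense. Whether several can be created simultaneously is listed as unknown in [KK]. Higher-order persistence conditions are given in [KR].

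In the other direction, a table near an ellipse with $1/q$-caustics for all $q\ge3$ is an ellipse [ADK, KS]. Koval [Ko] and Huang [Hu] prove local rigidity for other infinite families of rotation numbers. To our knowledge, no non-elliptic table with two rational caustics was known, even of finite smoothness.

### New results

Theorems 1 and 2 hold for inner billiards and, separately, for outer billiards.

**Theorem 1.** *Let $p_1/q_1\ne p_2/q_2$ lie in $(0,1/2]$ (inner) or $(0,1/2)$ (outer). Let $N>1$ satisfy $N\equiv1 \pmod{\operatorname{lcm}(q_1,q_2)}$, and let $\delta>0$. For every sufficiently small $\varepsilon>0$ there is a non-elliptic table with a $p_1/q_1$-caustic and a $p_2/q_2$-caustic whose support function satisfies*
$$h(\psi)=1+\varepsilon\cos N\psi+O(\varepsilon^2)\qquad\text{uniformly for }|\operatorname{Im}\psi|<\delta .$$

Taking $1/2$, $1/3$ and $N=7$ disproves Tabachnikov's conjecture in every regularity class.

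**Theorem 2.** *For every table $h_0$ there is $\delta>0$ with the following property. For every $\eta>0$ and every infinite set $\mathcal N$ of positive integers, there is a non-elliptic table $h$ with $|h-h_0|<\eta$ on $|\operatorname{Im}\psi|<\delta$ that has a $1/q$-caustic for infinitely many $q\in\mathcal N$.*

These denominators grow very fast, so Theorem 2 is consistent with the rigidity theorems above.

Hales [H] calls a centrally symmetric convex domain without corners *hexameral* if every boundary point is a side midpoint of a centrally symmetric circumscribed hexagon touching the domain at its side midpoints, and all these hexagons have the same area. The boundary is a *Radon curve* if the same holds for parallelograms.

**Theorem 3.** *There are real-analytic hexameral domains, other than ellipses, that are bounded by Radon curves.*

**Two conflicting statements.** The preprints [KK] and [KZh] state that certain deformations $1+\varepsilon h_1+O(\varepsilon^2)$ of the circle cannot keep both the $1/2$- and the $1/3$-caustic. As stated, this conflicts with Theorem 1. Both arguments use the obstruction of order $\varepsilon^2$, which lies in the harmonics that are nonzero multiples of 6. For $h_1=\cos7\psi$ the quadratic terms have only the harmonics $0,\pm14$, so this obstruction vanishes.

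In [KK] this case is discarded by a lemma asserting that a periodic analytic function of constant modulus on $\mathbb R$ is constant, which fails for $e^{iz}$. In [KZh] single harmonics are discarded by the normalization $h_1(0)=0$, which can be achieved by merely translating the table.

### Method

A *multi-curve*, in the terminology of Hales [H], is the simultaneous motion of all contact points of a critical polygon. We put several multi-curves on one boundary and vary them together. Related encodings appear in [BZ, GT] and, for hexameral domains, in [H]. Our Newton step for a single multi-curve follows Levi–Moser [LM] and [KZ].

The new ingredient is the solution of the coupled linearized equations. Each complexified multi-curve sweeps out an annulus. We arrange that the edge of each annulus protrudes from all the others along a set meeting every orbit. A pole placed there corrects one equation and is regular for the others.

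## 2. Multi-curves

### The equation

Fix $p/q$ and put $\omega=2\pi p/q$. Write
$$f^\pm(t)=f(t\pm\omega),\qquad \langle f\rangle(t)=\frac1q\sum_{k=0}^{q-1}f(t+k\omega).$$
Call $f$ *invariant* if $f=\langle f\rangle$. A multi-curve is described by a function $X$ with $X(t)-t$ periodic of period $2\pi$. The sides of the polygon at time $t$ have normal angles $X(t+k\omega)$.

In the **inner case** put
$$S(x,y)=2h\Big(\frac{x+y}2\Big)\sin\frac{y-x}2,\qquad \ell=2\sin\frac\omega2,\qquad \Psi=\frac{X+X^+}2,\qquad w=\frac2\ell\sin\frac{X^+-X}2 .$$
In the **outer case** put
$$S(x,y)=\frac{2h(x)h(y)-(h(x)^2+h(y)^2)\cos(y-x)}{2\sin(y-x)},\qquad \ell=2\tan\frac\omega2,\qquad \Psi=X,\qquad w=\frac{L_++L_-}\ell,$$
where
$$L_\pm=\pm\left(\frac{h(X^\pm)-h(X)\cos(X^\pm-X)}{\sin(X^\pm-X)}-h'(X)\right)$$
are the distances from a contact point to the two adjacent vertices. In both cases $\Psi$ is the normal angle of the table at the contact point. Define
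$$E=\frac{\partial_1S(X,X^+)+\partial_2S(X^-,X)}{\ell},\qquad F=\frac{\langle S(X,X^+)\rangle}\ell,\qquad a=\frac{\partial_{12}S(X,X^+)X'(X^+)'}{\ell}.$$
A *solution* is a real $X$ with $E=0$, $X'>0$, and $0<X^+-X<2\pi$ (inner) or $0<X^+-X<\pi$ (outer).

In the inner case $S$ is the Bialy–Mironov generating function [BM1]; see also [KR, §2]. The oriented line with normal angle $x$ and signed distance $-\partial_1S(x,y)$ from the origin reflects to the line with normal angle $y$ and signed distance $\partial_2S(x,y)$. A solution therefore gives an invariant family of periodic lines. Their envelope has support function $\Lambda$, where $\Lambda(X)=-\partial_1S(X,X^+)$.

In the outer case, differentiation gives $\ell E=(L_-^2-L_+^2)/2$. So $E=0$ says that the sides touch the table at their midpoints, and the vertices trace an invariant curve of periodic points.

For $p/q<1/2$, a solution thus gives a $p/q$-caustic whenever this envelope or vertex curve has positive curvature. This is an open condition. For $p/q=1/2$, a solution gives constant width.

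The derivative of $F$ with respect to $h$ in the direction $v$ is
$$Av=\langle w\cdot v\circ\Psi\rangle .$$
Differentiating $F$ in $t$, and then in $h$, gives
$$F'=\langle X'E\rangle,\qquad (Av)'=\langle X'\,D_hE[v]\rangle. \tag{1}$$

### Conventions

Let $\Sigma_r=\{t\in\mathbb C/2\pi\mathbb Z:|\operatorname{Im}t|<r\}$. Write $\|f\|_r$ for the supremum norm on $\Sigma_r$, and $[f]_r=\min_{c\in\mathbb C}\|f-c\|_r$. A holomorphic function is *real* if it is real on the real circle.

Our data depend on a parameter $n\to\infty$, later $1/\varepsilon$ or $q$. A quantity is *moderate* if it is $O(n^k)$ for some $k$, and *negligible* if it is $O(n^{-k})$ for every $k$. The letter $M$ denotes a moderate bound that may change from line to line. All widths $r$ are bounded and all periods $q$ are moderate.

A real pair $(h,X)$ is *regular on $\Sigma_r$* if:

- $X-\mathrm{id}$ is holomorphic on $\Sigma_r$ and bounded independently of $n$;
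- $h$ is holomorphic on $\Psi(\Sigma_r)$, and $\operatorname{Re}\Psi'\ge1/M$;
- $h\circ\Psi$, $(X')^{\pm1}$, $w^{\pm1}$, $a^{\pm1}$, $\langle1/a\rangle^{-1}$ and, in the outer case, $1/\sin(X^+-X)$ are bounded by $M$.

Integrating $\Psi'$ along segments in the universal cover gives
$$|\Psi(t)-\Psi(\zeta)|\ge|t-\zeta|/M. \tag{2}$$
Hence $\Psi$ is injective on $\Sigma_r$, and $\Psi(\Sigma_r)$ contains the $\theta/M$-neighbourhood of $\Psi(\Sigma_{r-\theta})$.

**Lemma 4 (Newton step).** *Let $(h,X)$ be regular on $\Sigma_r$, let $v$ be real and holomorphic on $\Psi(\Sigma_r)$, and put $\eta=\|E\|_r+\|v\circ\Psi\|_r$. Let $0<\theta<\min(1,r)$. There is $B=M\theta^{-\kappa}$, with $\kappa$ absolute and $M$ polynomial in $q$ and the regularity bounds, such that the following holds.*

*If $B\eta\le1$, there is a real $\hat X$ with $\hat\Psi(\Sigma_{r-\theta})\subset\Psi(\Sigma_r)$ and*
$$\|E(h+v,\hat X)\|_{r-\theta}\le B\big(\eta^2+[F+Av]_r\big).$$
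*The functions $X,\Psi,w,a$ change by at most $B\eta$ in $C^2(\Sigma_{r-\theta})$.*

*Proof.* Subtracting $E'\xi$ from $D_XE[X'\xi]$ gives the Levi–Moser identity
$$X'D_XE[X'\xi]=X'E'\xi+y-y^-,\qquad y=a(\xi^+-\xi).$$
If $\langle g\rangle=0$, the equation $z^+-z=g$ has the solution $z=q^{-1}\sum_{k=0}^{q-1}k\,g(\cdot+k\omega)$, of norm at most $q\|g\|$.

Put $f=X'(E+D_hE[v])$ and solve $y-y^-=\langle f\rangle-f$. Subtract the invariant function $\langle y/a\rangle/\langle1/a\rangle$ from $y$, so that $\langle y/a\rangle=0$. Then solve $\xi^+-\xi=y/a$ and set $\hat X=X+X'\xi$.

By (2) and Cauchy's estimates, $\|\xi\|_{r-\theta/4}\le B_1\eta$, where $B_1$, and $B_2$ below, have the same form as $B$. On $\Sigma_{r-\theta/2}$, the function $z\mapsto E(h+zv,X+zX'\xi)$ is holomorphic and bounded by $B_2$ for $|z|\le1/(B_2\eta)$. Its Taylor remainder at $z=1$, after the linear term, is therefore at most $2B_2^3\eta^2$. Consequently
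$$X'E(h+v,\hat X)=\langle f\rangle+X'E'\xi+O(MB_2^3\eta^2).$$
By (1), $\langle f\rangle=(F+Av)'$. Cauchy's estimates now give all the assertions. ∎

Put $K(z)=\frac12\cot\frac z2$ and
$$K_\zeta(t)=\langle K(\cdot-\zeta)\rangle(t)=\tfrac12\cot\frac{q(t-\zeta)}2,\qquad v_\zeta(\psi)=\frac{\Psi'(\zeta)}{w(\zeta)}K\big(\psi-\Psi(\zeta)\big).$$
Call a closed set $I\subset\mathbb R/2\pi\mathbb Z$ *full* if it meets every orbit of $x\mapsto x+2\pi/q$.

**Lemma 5 (poles).**

(a) *If $I$ is full and $g$ is invariant, holomorphic and bounded on $\Sigma_r$, then $g=\int K_\zeta\,d\nu(\zeta)$. Here $\nu$ is a complex measure on $\{\operatorname{Re}\zeta\in I,\ |\operatorname{Im}\zeta|=r\}$ of total variation at most $2\|g\|_r$.*

(b) *Let $\Psi,w$ be holomorphic near $\overline{\Sigma_r}$, with $\operatorname{Re}\Psi'\ge1/M$ and with $\Psi',\Psi'',w^{\pm1},w'$ bounded by $M$ on $\overline{\Sigma_r}$. For $\zeta\in\overline{\Sigma_r}$,*
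$$Av_\zeta=K_\zeta+G_\zeta,$$
*where $G_\zeta$ is holomorphic and moderately bounded on $\Sigma_r$. Changing $(\Psi,w)$ by $\eta$ in $C^2$, within these bounds, changes $G_\zeta$ by at most $M\eta$.*

*Proof.* (a) For $r'<r$ and $t\in\Sigma_{r'}$, the residue theorem gives
$$g(t)=\frac1{2\pi i}\int_{\partial\Sigma_{r'}}g(\zeta)K(\zeta-t)\,d\zeta .$$
Average in $t$. Since $K_\zeta$ depends only on $\zeta$ modulo $2\pi/q$, we may move the measure to $\operatorname{Re}\zeta\in I$. Take a weak limit as $r'\to r$.

(b) Choose lifts with $|\operatorname{Re}(t-\zeta)|\le\pi$. Put $K^*(z)=K(z)-1/z$ and $\Delta(t)=\int_0^1\Psi'(\zeta+z(t-\zeta))\,dz$. Then $w(t)K(\Psi(t)-\Psi(\zeta))-\frac{w(\zeta)}{\Psi'(\zeta)}K(t-\zeta)$ equals
$$\frac{(w/\Delta)(t)-(w/\Delta)(\zeta)}{t-\zeta}+w(t)K^*(\Psi(t)-\Psi(\zeta))-\frac{w(\zeta)}{\Psi'(\zeta)}K^*(t-\zeta).$$
We have $\operatorname{Re}\Delta\ge1/M$. By (2), the arguments of $K^*$ stay at distance at least $1/M$ from its poles. So each term is moderate, and is Lipschitz in $(\Psi,w)\in C^2$ with a moderate constant. Multiply by $\Psi'(\zeta)/w(\zeta)$ and average. ∎

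## 3. Correcting several multi-curves at once

Consider one function $h$ and a fixed number of multi-curves $X_1,\dots,X_m$, each with its own rotation number. A subscript $j$ refers to the $j$-th multi-curve. By *data* we mean a tuple $(g_j)$ of holomorphic functions with $g_j$ invariant for the $j$-th rotation.

Take widths with $2s\le r_j$ and $r_j+2s\le R_j$, where $s>0$ and $1/s$ is moderate. Take also a conjugation-invariant open set $W$, possibly empty. Assume that $h$ is holomorphic on $W\cup\bigcup_j\Psi_j(\Sigma_{R_j+s})$, and put
$$U(\sigma)=W\cup\bigcup_j\Psi_j(\Sigma_{r_j+\sigma}).$$

**Proposition 6.** *Assume the following.*

**(H1)** *Each $(h,X_j)$ is regular on $\Sigma_{R_j+s}$, and $E_j$ is negligible there.*

**(H2)** *For each $j$ there is a full set $I_j$ with this property: if $\operatorname{Re}\zeta\in I_j$ and $\big||\operatorname{Im}\zeta|-r_j\big|\le s$, then $\Psi_j(\zeta)$ has distance at least $1/M$ from $W$ and from every $\Psi_l(\Sigma_{R_l})$ with $l\ne j$.*

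**(H3)** *For each $k$ there is a moderate $M$ such that, for large $n$, all data with $\|g_j\|_{R_j}\le1$ admit a holomorphic $u$ on $U(2s)$ with $|u|\le M$ and $[A_ju-g_j]_{r_j+s}\le n^{-k}$ for all $j$.*

*Then, for large $n$, there are $\tilde h$ on $\tilde U(0)$ and $\tilde X_j$ on $\Sigma_{r_j}$, negligibly close to $h$ and $X_j$, such that each pair $(\tilde h,\tilde X_j)$ is regular and has $\tilde E_j=0$.*

*Moreover, if $-s\le\sigma<0$, then for all data bounded on the strips $\Sigma_{r_j+\sigma}$, the system $\tilde A_jv=g_j+\mathrm{const}$ has a holomorphic solution on $\tilde U(\sigma)$.*

*If all $q_j$ are even, $W=\emptyset$, and $h$ and $X_j-\mathrm{id}$ are $\pi$-periodic, then $\tilde h$ and $\tilde X_j-\mathrm{id}$ can be taken $\pi$-periodic.*

*Proof.* **Step 1: the linear system.** Let $|\sigma|\le s$. Let $(\tilde\Psi_j,\tilde w_j)$ be real, holomorphic near $\overline{\Sigma_{r_j+\sigma}}$, and within $\eta$ of $(\Psi_j,w_j)$ in $C^2$ on that strip. We claim that there is a moderate $M_0$ such that, if $\eta\le1/M_0$, all data with $[g_j]_{r_j+\sigma}\le1$ admit a holomorphic $v$ on $\tilde U(\sigma)$ with
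$$\tilde A_jv=g_j+\mathrm{const},\qquad |v|\le M/\theta\ \text{ on }\tilde U(\sigma-\theta)\quad(0<\theta<s). \tag{3}$$

Subtract constants from the $g_j$. By Lemma 5(a), write $g_j=\int K_{j,\zeta}\,d\nu_j$, with $\operatorname{Re}\zeta\in I_j$ and $|\operatorname{Im}\zeta|=r_j+\sigma$. Put
$$v^0=\sum_j\int v_{j,\zeta}\,d\nu_j,\qquad \tilde v^0=\sum_j\int\tilde v_{j,\zeta}\,d\nu_j .$$
By (2) and (H2), $\tilde v^0$ is holomorphic on $\tilde U(\sigma)$ and obeys the bound in (3). By Lemma 5(b),
$$f_j:=g_j-A_jv^0=-\int G_{j,\zeta}\,d\nu_j-\sum_{l\ne j}\int A_jv_{l,\zeta}\,d\nu_l .$$
By that lemma and (H2), the right side extends to the larger strip $\Sigma_{R_j}$ with a moderate bound. So (H3), with $k$ large enough, gives a moderately bounded $u$ on $U(2s)$ with $[A_ju-f_j]_{r_j+s}\le1/4$. Now
$$g_j-\tilde A_j(\tilde v^0+u)=(f_j-A_ju)+(A_jv^0-\tilde A_j\tilde v^0)+(A_j-\tilde A_j)u .$$
In the middle term the singular parts $K_{j,\zeta}$ cancel exactly. What remains is at most $M\eta$ on $\Sigma_{r_j+\sigma}$, by Lemma 5(b) and (H2). The last term is at most $M\eta$ by Cauchy's estimate for $u'$.

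For suitable $M_0$, the residual data therefore have $[\,\cdot\,]_{r_j+\sigma}\le1/2$. Iterating and summing the geometric series proves (3). For real data, averaging $v(\psi)$ with $\overline{v(\bar\psi)}$ makes $v$ real.

**Step 2: Newton's method.** Put $\sigma_k=2^{-k}s$, and let stage 0 be the given $h,X_j$. Suppose that at stage $k$ the pairs are regular on strips wider than $r_j+\sigma_k$ and satisfy the closeness condition of Step 1. Put $\eta_k=\max_j\|E_j\|_{r_j+\sigma_k}$.

By (1), $[F_j]_{r_j+\sigma_k}\le M\eta_k$. Apply Step 1 to the data $-F_j$, with $\sigma=\sigma_k$ and $\theta=\sigma_k/8$. This gives one function $v$ for which every $F_j+A_jv$ is constant, where the operators are those of stage $k$. Apply Lemma 4 to each multi-curve with this same $v$, with $r=r_j+7\sigma_k/8$ and $\theta=\sigma_k/8$.

The new pairs are defined on $\Sigma_{r_j+3\sigma_k/4}$. The corrections are at most $MC^k\eta_k$, and
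$$\eta_{k+1}\le MC^k\eta_k^2,$$
where $C$ is absolute and $M$ is independent of $k$. It follows that
$$MC^{k+1}\eta_k\le(MC\eta_0)^{2^k}.$$
Since $\eta_0$ is negligible, so is the sum of all corrections. Hence regularity, the closeness condition of Step 1 and the smallness condition of Lemma 4 persist by induction.

The corrections from stage $k$ onward are much smaller than $\sigma_k/M$. By (2), the limiting set $\tilde U(0)$ thus lies in the domain of every correction $v$. The iteration converges to the required $\tilde h,\tilde X_j$. Step 1, applied to the limit, gives the second assertion.

In the $\pi$-periodic case, replace each $v$ by $(v+v(\cdot+\pi))/2$. This leaves $A_jv$ unchanged because $q_j$ is even. The construction in Lemma 4 commutes with translation by $\pi$. ∎

## 4. Near the circle: proof of Theorems 1 and 3

Here $n=1/\varepsilon$ and $Q=\operatorname{lcm}(q_1,q_2)$. For Theorem 3 we use the outer billiard with rotation numbers $1/6,1/4$ and $N=14$. In all cases
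$$q_1\nmid N,\qquad q_2\nmid N,\qquad Q\nmid2N. \tag{4}$$

### 4.1 First order

Take $h=1+\varepsilon\cos N\psi$ and put $\alpha=\omega/2$. We find $X$ with $E=O(\varepsilon^2)$ and
$$\Psi=t+\varepsilon\gamma\sin Nt,\qquad w=1+\varepsilon\beta\cos Nt+O(\varepsilon^2). \tag{5}$$

In the inner case, take $X=t-\alpha+\varepsilon c\sin N(t-\alpha)$. The first-order equation is
$$N\sin\alpha\cos N\alpha-\cos\alpha\sin N\alpha+c\sin\alpha\sin^2N\alpha=0,$$
and $\gamma=c\cos N\alpha$, $\beta=c\cot\alpha\sin N\alpha$. For $N\equiv1\pmod q$ this gives $\gamma=\beta=-(N-1)\cot^2\alpha$.

In the outer case, take $X=t+\varepsilon\gamma\sin Nt$. Expanding $L_+-L_-=0$ and $L_++L_-$ gives
$$\gamma=\Big(N-\frac{\sin N\omega}{\sin\omega}\Big)\frac{\cos^2\alpha}{\sin^2N\alpha},\qquad \beta=\frac{\cos N\omega-\cos\omega}{2\sin^2\alpha}+\gamma\,\frac{\sin N\omega}{\sin\omega}.$$
For $N\equiv1\pmod q$ this is $\gamma=\beta=(N-1)\cot^2\alpha$. For $N=14$ it is $(\gamma,\beta)=(13,11)$ when $q=6$, and $(7,-1)$ when $q=4$.

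Since $\cot^2$ is strictly monotone on $(0,\pi/2]$, in every case we may number the two multi-curves so that
$$\Gamma:=\gamma_1-\gamma_2>0,\qquad \beta_1-\beta_2\ne N\Gamma. \tag{6}$$

### 4.2 An approximate linear solution

*Claim.* Let $(h,X_j)$ be within $O(\varepsilon^2)$ of the pairs in §4.1 on $\Sigma_{r'}$. Fix $0<r''<r'$ and $k$. Then data with $\|g_j\|_{r'}\le1$ admit $u$ with
$$\|u\|_{r''}=O(\varepsilon^{-1}),\qquad\|A_ju-g_j\|_{r''}=O(\varepsilon^k). \tag{7}$$

Let $P_j$ denote the $j$-th average and put $P=P_1P_2$. By (5), on any smaller strip,
$$A_ju=P_j(u+\varepsilon D_ju)+O(\varepsilon^2\|u\|),\qquad D_ju=\gamma_j\sin(Nt)\,u'+\beta_j\cos(Nt)\,u.$$
If $f$ has period $2\pi/Q$, then (4) gives
$$P_j(f\cos Nt)=0,\qquad P(D_1-D_2)(f\cos Nt)=\tfrac12(\beta_1-\beta_2-N\Gamma)f .$$
By (6), we can choose such an $f$ so that the functions $g_j^*=g_j-P_jD_j(f\cos Nt)$ satisfy $Pg_1^*=Pg_2^*$. Then
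$$u=\varepsilon^{-1}f\cos Nt+g_1^*+g_2^*-Pg_1^*$$
satisfies $A_ju=g_j+O(\varepsilon)$ on any smaller strip. Repeating this $k$ times proves (7).

### 4.3 Hypothesis (H1)

Fix $r=2\delta$, taking $\delta=1$ for Theorem 3. We start on $\Sigma_{11r}$ and choose summable losses of width, ending on $\Sigma_{10r}$. The constants in Lemma 4 are now independent of $\varepsilon$.

For the pairs in §4.1, the $\varepsilon^2$-term of $X_j'E_j$ has only the harmonics $0,\pm2N$. By (1),
$$F_j=\mathrm{const}+\varepsilon^2f_j+O(\varepsilon^3),$$
where $f_j$ has only the harmonics $\pm2N$ and vanishes unless $q_j\mid2N$. By (4), $P_j(f_1+f_2)=f_j$. So Lemma 4 with $v=-\varepsilon^2(f_1+f_2)$ reduces both errors to $O(\varepsilon^3)$, by corrections of size $O(\varepsilon^2)$.

Suppose both errors are $O(\varepsilon^k)$ with $k\ge3$. By (1) and (7), there is a real $v=O(\varepsilon^{k-1})$ with $[F_j+A_jv]=O(\varepsilon^{k+1})$. Lemma 4 reduces the errors to
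$$O(\varepsilon^{2k-2}+\varepsilon^{k+1})=O(\varepsilon^{k+1}),$$
by corrections of size $O(\varepsilon^{k-1})$.

Let the number of steps tend to infinity sufficiently slowly as $\varepsilon\to0$. We obtain regular pairs on $\Sigma_{10r}$, within $O(\varepsilon^2)$ of those in §4.1, with negligible errors. For Theorem 3 we keep everything $\pi$-periodic by averaging each $v$ as before.

### 4.4 Hypothesis (H2)

Put $k_j=q_j/\gcd(q_j,N)$ and $c_j=\cos(\pi/k_j)$. By (4), both $k_j$ are at least 2 and they are not both 2. Hence $c_j\ge0$ and $c_1+c_2>0$. Along an orbit of $x\mapsto x+2\pi/q_j$, the angle $Nx$ takes $k_j$ equally spaced values. So the sets
$$I_1=\{\cos Nx\ge c_1\},\qquad I_2=\{\cos Nx\le-c_2\}$$
are full for the respective rotations.

On $\Sigma_{8r}$, the maps $\varphi_1=\Psi_2^{-1}\circ\Psi_1$ and $\varphi_2=\Psi_1^{-1}\circ\Psi_2$ equal $\zeta\pm\varepsilon\Gamma\sin N\zeta+O(\varepsilon^2)$. The remainders are real, so on $\Sigma_{7r}$ their imaginary parts are $O(\varepsilon^2|\operatorname{Im}\zeta|)$. Since $\operatorname{Im}\sin N(x+iy)=\cos Nx\sinh Ny$, we get
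$$|\operatorname{Im}\varphi_j(\zeta)|\ge\big(1+\varepsilon\Gamma Nc_j-O(\varepsilon^2)\big)|\operatorname{Im}\zeta|\qquad(\operatorname{Re}\zeta\in I_j,\ \zeta\in\Sigma_{7r}).$$
Put
$$e_1=1,\qquad e_2=1+\tfrac12\varepsilon\Gamma N(c_1-c_2),\qquad\lambda=1+\tfrac13\varepsilon\Gamma N(c_1+c_2).$$
Call $|\operatorname{Im}\zeta|/e_j$ the *height* of $\zeta$ for the $j$-th multi-curve. For small $\varepsilon$ we obtain:

$(*)$ If $\operatorname{Re}\zeta\in I_j$ and $\zeta\in\Sigma_{7r}$, the height of $\varphi_j(\zeta)$ for the other multi-curve is at least $\lambda$ times the height of $\zeta$.

Take $r_j=e_jr$, $R_j=\lambda^{1/2}r_j$, $s=\varepsilon^2$ and $W=\emptyset$. Then $(*)$ and (2) give (H2), with distances at least a constant times $\varepsilon$.

### 4.5 Hypothesis (H3)

We push poles away from the real circle, in the spirit of Runge's theorem. By Lemma 5(a), data bounded on the strips $\Sigma_{R_j}$ are superpositions of *elementary data*: $K_{j,\zeta}$ in one equation and $0$ in the other. Here $\operatorname{Re}\zeta\in I_j$ and $\zeta$ has height $\lambda^{1/2}r$.

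Let $l$ be the other index and $\zeta'=\varphi_j(\zeta)$. Then $v_{j,\zeta}=\mu v_{l,\zeta'}$ with $\mu=1+O(\varepsilon)$. By Lemma 5(b), subtracting $(A_1v_{j,\zeta},A_2v_{j,\zeta})$ from the elementary data leaves
$$-G_{j,\zeta}\ \text{ in equation }j,\qquad-\mu K_{l,\zeta'}-\mu G_{l,\zeta'}\ \text{ in equation }l.$$
The $G$-terms are $O(1)$ on $\Sigma_{4r}$. Translate $\zeta'$ by a multiple of $2\pi/q_l$, chosen measurably, so that $\operatorname{Re}\zeta'\in I_l$. This does not change $K_{l,\zeta'}$. Repeat the operation on this new pole, and continue while the height is below $5r$.

By $(*)$ there are $O(1/\varepsilon)$ steps, so all products of the factors $\mu$ are $O(1)$. Each pole $\Psi_j(\zeta)$ that is used has height at least $\lambda^{1/2}r$ for both multi-curves. Its distance from $U(2s)$ is therefore at least a constant times $\varepsilon$.

Summing over the steps and integrating over the elementary data gives $u_1=O(\varepsilon^{-2})$ on $U(2s)$ such that $g_j-A_ju_1$ extends to $\Sigma_{4r}$ with bound $O(\varepsilon^{-1})$. Apply (7) to this remainder, with $r'=4r$ and $r''=3r$. This proves (H3).

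### 4.6 Conclusion

Proposition 6 gives $\tilde h=1+\varepsilon\cos N\psi+O(\varepsilon^2)$ on $\tilde U(0)\supset\Sigma_\delta$, together with two solutions. For rotation numbers below $1/2$, the corresponding curves are $C^2$-close to circles, so they are caustics.

An ellipse within $O(\varepsilon)$ of the unit circle has harmonics of order at least 3 of size $O(\varepsilon^2)$. Since $N\ge5$, our table is not an ellipse. This proves Theorem 1.

In the setting of Theorem 3, $\pi$-periodicity makes the table, the hexagons and the quadrilaterals centrally symmetric. The polygons touch at their side midpoints, and the contact points run over the whole boundary. Their areas $q_j\ell_jF_j$ are constant by (1). This proves Theorem 3. ∎

## 5. Infinitely many caustics: proof of Theorem 2

### 5.1 Approximate solutions near the boundary

Put $d=y-x$ and $c=(x+y)/2$. Subtracting from $S$ the integral $\int_x^yh$ (inner) or $\frac12\int_x^y(h^2-h'^2)$ (outer) does not change $E$. What remains is holomorphic near $d=0$ and odd in $d$:
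$$T(x,y)=f_0(c)d^3+f_1(c)d^5+\cdots .$$
The coefficients are
$$\text{inner:}\quad f_0=-\frac\rho{24},\qquad \frac{f_1}{f_0}=\frac{\rho''-\rho}{80\rho};$$
$$\text{outer:}\quad f_0=\frac{\rho^2}{24},\qquad \frac{f_1}{f_0}=\frac{\rho''}{20\rho}+\frac{\rho'^2}{60\rho^2}+\frac1{10}.$$
The inner formulas are direct Taylor expansions. The outer ones follow by expanding $T=\frac12\int_x^y\rho z$, where $z''+z=-\rho$ and $z(x)=z(y)=0$. Here $h+z$ is the support function of the vertex.

Let $X_\infty$ be the Lazutkin parametrization [La]. It is defined by $X_\infty(0)=0$, periodicity of $X_\infty-\mathrm{id}$, and
$$f_0(X_\infty)X_\infty'^3=C_0,$$
where $C_0$ is a nonzero constant.

**Lemma 7.** *Suppose that $X_\infty$ is holomorphic with $\operatorname{Re}X_\infty'>0$ near $\overline{\Sigma_R}$, and that $h$ is holomorphic near $X_\infty(\overline{\Sigma_R})$. For $\omega=2\pi/q$ and $n=q\to\infty$, there is $X$ such that $(h,X)$ is regular on $\Sigma_R$, $E$ is negligible, $w$ is uniformly bounded, and*
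$$\Psi(t)=X_\infty\big(t+\omega^2b(t)+O(\omega^4)\big). \tag{8}$$
*The function $b$ is real, holomorphic, periodic and independent of $q$. It is nonconstant if the table is not an ellipse.*

*Proof.* The expression $\ell E$ is the variational derivative of $\int T(X(t-\omega/2),X(t+\omega/2))\,dt$. After an integration by parts, the integrand is
$$\omega^3\Big(f_0(X)X'^3+\omega^2\big(f_1(X)X'^5-\tfrac14f_0(X)X'X''^2\big)+\cdots\Big).$$
Hence
$$\ell X'E=-\omega^3\frac d{dt}\Big(2f_0(X)X'^3+\omega^2\big(4f_1(X)X'^5+\tfrac12X'^2(f_0(X)X'')'\big)\Big)+O(\omega^7),$$
and the full expansion contains only odd powers of $\omega$.

Substitute $X=X_\infty(t+\omega^2b_1+\omega^4b_2+\cdots)$. Then $f_0(X)X'^3=C_0(1+\omega^2b_1'+\cdots)^3$. At each order we must therefore equate $6C_0b_k''$ to a known periodic function holomorphic near $\overline{\Sigma_R}$. That function has mean zero, because $X'E$ always has mean zero by (1). So all $b_k$ exist. Truncating at an order that tends to infinity sufficiently slowly makes $E$ negligible. In the inner case, we finally replace $X(t)$ by $X(t-\omega/2)$.

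As $q\to\infty$, we have $X,\Psi\to X_\infty$ and $a\to-6C_0$. Also $w$ tends to $X_\infty'$ (inner) or $\rho(X_\infty)X_\infty'$ (outer), and $\sin(X^+-X)/\omega\to X_\infty'$. These limits have no zeros, so the pair is regular.

Define $V$ by $X_\infty'=V(X_\infty)$. The equation at order $\omega^5$ gives
$$b_1'=\mathrm{const}-\frac{2f_1}{3f_0}V^2-\frac{VV''-2V'^2}{12},$$
with the right side evaluated at $X_\infty$. In the outer case $b=b_1$. In the inner case, taking midpoints adds $\omega^2X_\infty''/8$, so $b'=b_1'+VV''/8$.

Put $\chi=\rho^{-1/3}$. Then $V=C\chi$ (inner) or $V=C\chi^2$ (outer) for some $C>0$, and substitution gives
$$\text{inner:}\quad b'=\mathrm{const}+\frac{C^2}{120}\big(4(\chi^2)''+\chi^2\big),\qquad\text{outer:}\quad b'=\mathrm{const}-\frac{C^2}{15}\chi^3(\chi+\chi'').$$
By periodicity, the first expression is constant only if $\chi$ is constant, that is, for a circle. In the second, $\chi^3(\chi+\chi'')$ is the affine curvature, which is constant only for ellipses. ∎

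### 5.2 The induction

An *$m$-configuration* consists of a non-elliptic table $h$, solutions $X_1,\dots,X_m$ giving $1/q_j$-caustics, and widths $r_j>0$ for $j\in\{1,\dots,m,\infty\}$. Put $\Psi_\infty=X_\infty$, $Z_j=\Psi_j(\overline{\Sigma_{r_j}})$ and $Z=\bigcup_jZ_j$. We require:

**(a)** $h$ is holomorphic near $Z$. For $j\le m$, the pair $(h,X_j)$ is regular, with finite bounds, on a strip wider than $r_j$. The map $X_\infty$ is holomorphic with $\operatorname{Re}X_\infty'>0$ near $\overline{\Sigma_{r_\infty}}$.

**(b)** There are closed arcs $I_j$, full for $j\le m$ and of positive length for $j=\infty$, such that $\Psi_j(x+ir_j)\notin Z_l$ whenever $x\in I_j$ and $l\ne j$.

**(c)** For all data $(g_j)_{j\le m}$ holomorphic near the closed strips $\overline{\Sigma_{r_j}}$, the system $A_jv=g_j+\mathrm{const}$ has a solution holomorphic near $Z$.

The arc $I_\infty$ reserves room for future caustics. Every non-elliptic table is a 0-configuration when $r_\infty$ is small.

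**Lemma 8.** *Given an $m$-configuration, for every sufficiently large $q$ there is an $(m+1)$-configuration with the same $q_1,\dots,q_m$ and with $q_{m+1}=q$. The old widths decrease by $O(q^{-3})$. The changes in $h$ on $X_\infty(\Sigma_{r_\infty})$, and in $X_j$ on $\Sigma_{r_j}$ for $j\le m$, are negligible.*

*Proof.* By compactness, choose $s_1>0$, independent of $q$, such that (a) holds with widths $r_j+3s_1$ and (b) holds with $Z_l$ replaced by $\Psi_l(\overline{\Sigma_{r_l+2s_1}})$. Let $\omega=2\pi/q$, and take $X_{m+1}$ from Lemma 7 with $R=r_\infty+2s_1$.

Write $b=\sum\hat b_ke^{ikt}$. Then
$$\operatorname{Im}b(x+ir_\infty)=i\sum_k\hat b_k\sinh(kr_\infty)e^{ikx}.$$
This analytic function of $x$ is nonconstant, so it is nonconstant on $I_\infty$. Choose a number $\tau$ and closed arcs $I',I''\subset I_\infty$ of positive length such that the function exceeds $\tau$ on $I'$ and is less than $\tau$ on $I''$. Set
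$$r_{m+1}=r_\infty-\tau\omega^2,\qquad s=\omega^3,\qquad W=X_\infty(\Sigma_{r_\infty}),\qquad I_{m+1}=I',$$
$$R_j=r_j+s_1\quad(j\le m),\qquad R_{m+1}=r_\infty+s_1.$$
For large $q$, the arc $I'$ is full and (H1) holds.

*Hypothesis (H2).* By reality it suffices to consider upper edges. Since $\Psi_{m+1}\to X_\infty$, all required separations follow from the strengthened (b), except that between the new multi-curve and $W$. For $x\in I'$ and $|y-r_{m+1}|\le s$, equation (8) gives
$$\operatorname{Im}X_\infty^{-1}\big(\Psi_{m+1}(x+iy)\big)=r_\infty+\omega^2\big(\operatorname{Im}b(x+ir_\infty)-\tau\big)+O(\omega^3).$$
So the distance from $W$ is at least a constant times $\omega^2$. This proves (H2). In the same way, for $x\in I''$,
$$\operatorname{Im}\Psi_{m+1}^{-1}\big(X_\infty(x+ir_\infty)\big)=r_{m+1}+\omega^2\big(\tau-\operatorname{Im}b(x+ir_\infty)\big)+O(\omega^4). \tag{9}$$

*Hypothesis (H3).* Let $Y$ be the Banach space of data $(g_j)_{j\le m}$ bounded on the strips $\Sigma_{R_j}$. Let $Y_k$ consist of those data for which the system in (c) has a solution holomorphic and bounded by $k$ on the $1/k$-neighbourhood of $Z$.

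The sets $Y_k$ are convex and symmetric. They are closed by Montel's theorem and cover $Y$ by (c). By Baire's theorem, one of them contains a ball about $0$. Thus, for data of norm at most 1, the first $m$ equations have an exact solution $u$ bounded by a fixed constant on a fixed neighbourhood of $Z$. For large $q$, this neighbourhood contains $U(2s)$.

The remaining error $A_{m+1}u-g_{m+1}$ is uniformly bounded on $\Sigma_{r_\infty+s_2}$, for some $s_2>0$ independent of $q$. All its harmonics are multiples of $q$. It is therefore within $O(e^{-qs_2/2})$ of a constant on $\Sigma_{r_{m+1}+s}$. This proves (H3).

*The new configuration.* Apply Proposition 6. For large $q$, the function $\tilde h$ defines a non-elliptic table and the old caustics keep positive curvature. The new envelope or vertex curve tends to the boundary in $C^2$ as $q\to\infty$, so it is also a caustic.

The inverse of $\tilde X_\infty$ is a normalized primitive of $\tilde f_0^{1/3}$, and $\tilde h-h$ is negligible on $W$. By Cauchy's estimates, $\tilde X_\infty-X_\infty$ is negligible in $C^1$ on $\Sigma_{r_\infty-s/4}$.

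Decrease all widths, including $r_\infty$, by $s/2$, and replace $I_\infty$ by $I''$. Then $\tilde Z_\infty\subset W$, so (a) holds. For $j\le m+1$, condition (b) follows from (H2). For $j=\infty$, it follows from the old condition (b) and from (9), whose margin of order $\omega^2$ dominates $s$. Finally, (c) is the second assertion of Proposition 6 with $\sigma$ slightly larger than $-s/2$. ∎

### 5.3 Passing to the limit

Given $h_0$, choose $r_\infty$ so small that (a) holds, and choose $\delta>0$ with $\overline{\Sigma_\delta}\subset X_\infty(\Sigma_{r_\infty})$. If $h_0$ is an ellipse, first add an arbitrarily small multiple of $\cos3\psi$.

Apply Lemma 8 repeatedly, with $q_1<q_2<\cdots$ in $\mathcal N$. At each stage there are only finitely many open conditions to preserve. We can therefore take each new denominator so large that:

- the inclusion $\overline{\Sigma_\delta}\subset X_\infty(\Sigma_{r_\infty})$ persists, and each $r_j$ stays above half its initial value;
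- the changes in $h$ on $\Sigma_\delta$ are summable, with total less than $\eta$, and so small that the limit is a non-elliptic table;
- for each $j$, the changes in $h$ and $X_j$ after stage $j$ are summable and so small that the strict inequalities defining a solution, and the positive curvature of the $j$-th caustic, hold in the limit.

The limit $h$ is holomorphic on $\Sigma_\delta$. Each $X_j$ converges on a strip of positive width, and the equations $E_j=0$ pass to the limit. The limiting table has a $1/q_j$-caustic for every $j$. ∎
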